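# Detectable changes in sparse dependent dynamic random dot product graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which changes of the latent distribution can be detected in a sequence of random dot product graphs with bounded average degree. The latent distribution is nonparametric and may be arbitrarily dependent over time. Every such model has a *visible part*: a projection of its latent positions, selected by a variational problem that does not involve the network size $n$. We prove that the visible part is a complete invariant. If two models have the same visible part up to isometry, their networks can be coupled to differ in $o(n)$ edges. Otherwise, one realization separates them with exponentially small error.

Bollobás and Riordan asked when two kernels generate essentially the same sparse graph. Our theorem answers this for all bounded finite-rank kernels that are bounded away from zero, including all stochastic block models with positive rates. It also gives a necessary and sufficient condition for change point localization that tolerates $o(n)$ corrupted edges.

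**Keywords:** Dependent dynamic networks, Sparse random dot product graphs, Identifiability, Change point localization.

## 1 Introduction

Networks recorded over time are often very sparse, and one wants to know whether, and when, the mechanism behind them has changed. Change point methods exist for independent Bernoulli networks (Wang et al., 2021) and for dense random dot product graphs with dependent latent positions (Madrid Padilla et al., 2022). The second paper raises two questions that we treat together. When does a change in the latent distribution show up in the law of the data? What happens when the networks are sparse?

In large dense networks, every change of the kernel other than a relabelling eventually shows (Diaconis and Janson, 2008). This fails at bounded average degree, where two weak communities generate a graph contiguous to an Erdős–Rényi graph (Mossel et al., 2015). Bollobás and Riordan (2011) asked which pairs of kernels generate essentially the same graph, in the sense that the graphs can be coupled to differ in $o(n)$ edges.

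Progress has concentrated on the case where one of the two graphs is Erdős–Rényi. Following the predictions of Decelle et al. (2011), thresholds were found for two symmetric communities (Massoulié, 2014; Mossel et al., 2015, 2018), for disassortative symmetric models (Coja-Oghlan et al., 2018) and for three symmetric communities (OpenAI, 2026). Banks et al. (2016) gave general bounds. For dynamic and multilayer models, see Ghasemian et al. (2016) and Gong et al. (2026). When both models have structure, their local limits must agree, a condition characterized by Hladký et al. (2024). That condition is not sufficient, and we know of no general criterion in the literature, even for block models.

### 1.1 Random dot product graph models

Fix the number $T$ of snapshots. For $t\in[T]$, let $E_t$ be a finite-dimensional real space with a nondegenerate symmetric bilinear form. Put $E=\bigoplus_tE_t$ and $\langle x,y\rangle_t=\langle x(t),y(t)\rangle$.

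**Definition 1 (Sparse dynamic model).** A *model* is a compactly supported law $F$ on $E$ such that, for $X\sim F$, the support of each $X(t)$ spans $E_t$, and for some $w>0$,
$$w\le\langle x,y\rangle_t\le 1/w\qquad\text{for all }x,y\in\operatorname{supp}F,\ t\in[T].$$
Given i.i.d. $X_1,\dots,X_n\sim F$, the edges $A_{ij}(t)$, $i<j$, are independent Bernoulli variables with means $\langle X_i,X_j\rangle_t/n$. The law of $A$ is $P_n^F$.

Positive definite forms give random dot product graphs. Indefinite forms give their generalized version (Rubin-Delanchy et al., 2022), which contains every block model with positive rates. The dependence among $X(1),\dots,X(T)$ is unrestricted.

**Definition 2 (Isometry and equivalence).** Models $F,F'$ are *isometric* if there are linear bijections $E_t\to E_t'$ that preserve the forms and jointly carry $F$ to $F'$. They are *equivalent* if $d_n(F,F')\to0$, where
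$$d_n(F,F')=\frac1n\min_{\text{couplings}}\mathbb E\sum_{t}\sum_{i<j}|A_{ij}(t)-A'_{ij}(t)|.$$

### 1.2 List of contributions

First, Theorem 1 classifies all models up to equivalence. Each model is equivalent to its visible part, and models with non-isometric visible parts are exponentially distinguishable. No symmetry, convexity, spectral gap or signal strength condition is imposed.

Second, Theorem 2 applies this to the bounded-degree version of the change point model of Madrid Padilla et al. (2022). One estimator, which knows neither the latent distributions nor their exact dimensions, recovers the change points exactly whenever they are visible. An invisible change point can be removed by editing $o(n)$ edges.

Section 2 gives the setup and the method, and Section 3 the results. All proofs are in the appendices.

## 2 Methodology

### 2.1 Setup

**Model 1.** Fix $T$, $d$, $w$ and $\rho\in[0,1)$. Let $\mathcal C=\{\eta_1<\dots<\eta_K\}\subset\{2,\dots,T\}$ and $\eta_0=1$. Let $F_0,\dots,F_K$ be laws on $\mathbb R^d$ with $x^\top y\in[w,1/w]$ on each support. At time $\eta_k$, a node draws a fresh position from $F_k$. At each later time in that segment, it keeps its position with probability $\rho$ and otherwise redraws it from $F_k$.

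The law of a node's trajectory is a model in the sense of Definition 1, with $E_t$ the span of the current support. Write $\Theta_{\mathcal C}$ for the set of these laws as $F_0,\dots,F_K$ vary, and $\Theta=\bigcup_{\mathcal C}\Theta_{\mathcal C}$.

### 2.2 Methods

Let $F$ be a model and $\mathcal K$ the convex hull of its support. For a probability measure $\pi$ on $\mathcal K$, consider the following one-node experiment. Draw $X\sim F$ and observe a Poisson process $\Pi$ on $[T]\times\mathcal K$ with intensity $\langle X,m\rangle_t\,\pi(dm)$. The points stand for neighbours, each reporting the posterior mean $m$ of its own position.

Relative to the reference process with intensity $\pi(dm)$ for each $t$, the density of $\Pi$ is
$$Z_\pi(\Pi)=\int \exp\Big\{-\sum_t\int(\langle x,m\rangle_t-1)\,\pi(dm)\Big\}\prod_{(t,m)\in\Pi}\langle x,m\rangle_t\;F(dx).$$
Let $\mathsf m_\pi(\Pi)=\mathbb E[X\mid\Pi]$, and let $\Phi(\pi)$ be its law. With $\ell(z)=z\log z-z+1$, define
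$$\psi(\pi)=\mathbb E\log Z_\pi(\Pi),\qquad Q(\pi,\pi')=\sum_t\iint\ell(\langle m,m'\rangle_t)\,\pi(dm)\,\pi'(dm'),$$
$$B(\pi)=\psi(\pi)-\tfrac12Q(\pi,\pi).$$
These are the density evolution map and the Bethe functional of Decelle et al. (2011). The fixed points of $\Phi$ form a nonempty compact set (Appendix A). Let $B^*(F)$ be the maximum of $B$ on this set, and call the maximizers *optimal*.

**Definition 3 (Visible part).** For a fixed point $\pi$, put $V_t(\pi)=\operatorname{span}\{m(t):m\in\operatorname{supp}\pi\}$ and $V(\pi)=\bigoplus_tV_t(\pi)$. Choose an optimal $\pi$ with $\dim V(\pi)$ minimal. The *visible part* $F^\circ$ is the law of the orthogonal projection of $X$ onto $V(\pi)$. The model is *reduced* if $V(\pi)=E$ for every optimal $\pi$.

Lemma 1 below shows that the projection exists. Theorem 1 shows that $F^\circ$ does not depend on the choice of $\pi$, up to isometry.

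Call a function of $A$ *Lipschitz* if adding or deleting one edge changes it by at most one. By Kantorovich duality, for any models $G,G'$ there is a Lipschitz $f_{G,G'}$ whose expectations under the two differ by $n\,d_n(G,G')$. Our estimator is a minimum distance rule in the manner of Yatracos (1985).

**Algorithm 1.**

INPUT: the data $A$, a tolerance $\delta$, and a finite $\delta$-net $\mathcal N$ of $(\Theta,d_n)$.

1. For $F\in\Theta$, set $\operatorname{fit}(F)=n^{-1}\max_{G,G'\in\mathcal N}|f_{G,G'}(A)-\mathbb E_Ff_{G,G'}|$.
2. Find a smallest set $\widehat{\mathcal C}$ such that some $F\in\Theta_{\widehat{\mathcal C}}$ has $\operatorname{fit}(F)\le\delta$. Take $\widehat{\mathcal C}=\emptyset$ if there is none.

OUTPUT: $\widehat{\mathcal C}$.

## 3 Theory

### 3.1 Characterizations of the changes

**Lemma 1.** *Let $\pi$ be a fixed point for $F$. The form is nondegenerate on each $V_t(\pi)$, and the orthogonal projection $P$ onto $V(\pi)$ satisfies*
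$$\mathbb E[X\mid PX]=PX.\tag{1}$$
*The law of $PX$ is a model. Its fixed points are exactly those of $F$ supported on $V(\pi)$, with the same values of $B$. In particular, $F^\circ$ is reduced and $B^*(F^\circ)=B^*(F)$.*

**Theorem 1.** *Let $F$ and $F'$ be models with the same $T$.*

1. *$F$ is equivalent to $F^\circ$.*
2. *If $F^\circ$ and $F'^\circ$ are isometric, then $F$ and $F'$ are equivalent, and both Kullback–Leibler divergences between $P_n^F$ and $P_n^{F'}$ are $o(n)$. Any tests whose power stays bounded away from zero have size at least $e^{-o(n)}$.*
3. *Otherwise $\liminf_nd_n(F,F')>0$. There are $c>0$ and tests whose two error probabilities are at most $e^{-cn}$ for large $n$, even if an adversary alters $cn$ edges.*

We comment on what the theorem says.

- **Block models.** Projections satisfying (1) merge communities along an equitable partition. Every sparse block model is therefore equivalent to one of its quotients, and this quotient is a complete invariant. When it has a single block, the model is equivalent to an Erdős–Rényi graph.
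- **Dimension.** Every model equivalent to $F$ has dimension at least that of $F^\circ$. Every equivalent block model has at least as many communities as $F^\circ$ has atoms.
- **Visibility is not decided by eigenvalue size.** Take $T=1$ and $X=(\sqrt{c_0},\sqrt a\,\sigma,\sqrt a\,\tau,\sqrt b\,\sigma\tau)$, with independent signs $\sigma,\tau$ and $c_0>2a+b$. If the $\sigma$ and $\tau$ coordinates are visible, then (1) makes the last coordinate visible for every $b>0$.

For part 1, we decorate the graph with finitely many edge labels that depend only on the projected positions. Given the labels around each node, the graph is then almost uniformly wired. This holds under both $F$ and $F^\circ$, and yields the coupling. The argument resembles Ornstein's (1974) theory of finitely determined processes. It uses the counting of Bordenave and Caputo (2015), endogeny in the sense of Aldous and Bandyopadhyay (2005), and a transport inequality as in Marton (1996).

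For part 3, we compute the posteriors of both models on the same graph. If the models are equivalent, they predict the edges of a new node in the same way. This forces an isometry between their visible parts.

Along the way we need the fact that $B^*(F)$ is the limiting divergence per node from an Erdős–Rényi graph. Decelle et al. (2011) predicted this formula. Cases of it, or related formulas, appear in Coja-Oghlan et al. (2018), Abbe et al. (2021), Gu and Polyanskiy (2023) and Dominguez and Mourrat (2024). Here it is a tool, which we prove in full and do not present as our contribution. Its upper bound follows the scheme of Aizenman et al. (2003), with pinning as in Montanari (2008). The monotonicity in Lemma 4(c) is modelled on the potential method of Kumar et al. (2014).

### 3.2 Consistent estimation of change points

**Lemma 2.** *The visible part of a law in $\Theta_{\mathcal C}$ is again given by Model 1, with the same $\mathcal C$ and $\rho$. Each $F_k$ is replaced by a projection $\bar F_k$ that is determined by $F_k$, $\rho$ and the length of segment $k$.*

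**Definition 4 (Visible change point).** If $\rho=0$, the change point $\eta_k$ is *visible* unless $\bar F_{k-1}$ and $\bar F_k$ are isometric. If $\rho>0$, it is visible unless they are two point masses of equal norm.

**Theorem 2.** *Let the data follow Model 1 with change points $\mathcal C$.*

1. *Run Algorithm 1 with $\delta_n\to0$, where $\delta_n\ge n^{-1/8}$ tends to zero slowly enough that one can take $|\mathcal N|\le n$. If every change point is visible, then for large $n$,*
$$\mathbb P(\widehat{\mathcal C}=\mathcal C)\ge1-e^{-\sqrt n},$$
*even if an adversary alters $n\delta_n/2$ edges.*
2. *If $\eta_k$ is not visible, then the model is equivalent to one in $\Theta_{\mathcal C\setminus\{\eta_k\}}$.*

The tolerance $\delta_n$ may vanish arbitrarily slowly. Visibility is therefore necessary and sufficient for localization that withstands $o(n)$ corrupted edges. No spacing condition is needed beyond the one implicit in $\bar F_k$.

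Temporal dependence can help. When $\rho>0$, a change point is visible as soon as one adjacent segment has a visible part other than a point mass, even if $F_{k-1}=F_k$. The reason is that the positions are redrawn there.

### 3.3 Possible extensions

**Vanishing rates and infinite rank.** Both restrictions enter through the finite set of side observations in Appendix A. We have not removed them.

**Contiguity.** Equivalence rules out robust tests and exponentially reliable tests. It does not rule out fragile tests whose errors vanish slowly, such as those based on cycle counts. We do not determine which equivalent pairs are contiguous.

## 4 Discussions

At bounded degree, the robustly identifiable content of a dynamic random dot product graph is the law of a projection of its latent trajectories. The results are for fixed $T$ and are information-theoretic. Algorithm 1 is not efficient, so we report no experiments. Growing $T$ and the computational counterpart of the visible part remain open.

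## Appendix A. Preliminaries

Constants $c,C>0$ depend only on the models involved. We write $|\cdot|$ for a Euclidean norm on $E$, and $H$ for entropy.

**Lemma 3.** *For Lipschitz $f$ and $\delta\le1$, we have $\mathbb P(|f(A)-\mathbb Ef(A)|\ge\delta n)\le4e^{-c\delta^2n}$. Also, for large $n$,*
$$\mathrm{KL}(P_n^F\|P_n^{F'})+\mathrm{KL}(P_n^{F'}\|P_n^F)\le Cn\,d_n(F,F').$$

*Proof.* Given the positions, the edge exposure martingale has increments at most one and total conditional variance at most $Cn$, so Freedman's inequality applies. The conditional mean changes by at most $C$ when one position changes, so McDiarmid's inequality applies to it. This gives the first bound.

Adding an edge multiplies either likelihood by a factor in $[c/n,C/n]$. Hence $\log(dP_n^F/dP_n^{F'})$ is $C$ times a Lipschitz function. The difference of its two expectations is the sum of the divergences. ∎

In Appendices B–D we replace the Bernoulli edges by Poisson variables with the same means. The two versions can be coupled with $O(1)$ expected differences, so $d_n$ changes by $O(1/n)$. The divergence bound of Lemma 3 holds for the Poisson version by the same proof.

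**Side observations.** Fix $r_0>0$ and a finite set $\mathcal Y\subset E$ with two properties: $\operatorname{conv}\mathcal Y$ contains the $r_0$-neighbourhood of $\mathcal K$, and $\langle x,y\rangle_t\ge w/2$ for $x\in\mathcal K$, $y\in\mathcal Y$. Let $\omega$ be counting measure on $\mathcal Y$.

The definitions of $Z,\mathsf m,\Phi,\psi$ extend to finite measures $\nu$ on $\operatorname{conv}\mathcal Y$. They are weakly continuous in $\nu$, since the likelihoods are continuous and lie between $C^{-1-|\Pi|}$ and $C^{1+|\Pi|}$. A *side observation at rate $\varepsilon$* is the experiment with $\nu=\varepsilon\omega$. Its entropy is at most $C\varepsilon\log(1/\varepsilon)$ for $\varepsilon\le1/2$. Put $\Phi_\varepsilon(\pi)=\Phi(\pi+\varepsilon\omega)$.

The function $\psi(\nu)$ is a divergence from the reference process, and a new point $(t,m)$ arrives at conditional rate $\langle\mathsf m,m\rangle_t$. The chain rule therefore gives
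$$\frac{d}{du}\psi(\nu+u\nu')=Q\big(\Phi(\nu+u\nu'),\nu'\big).\tag{2}$$

Write $\preceq$ for the convex order. A $\preceq$-increasing sequence of laws on $\mathcal K$ converges weakly.

**Lemma 4.** *Let $0\le\varepsilon\le1$.*

*(a) $\Phi_\varepsilon(\pi)$ is $\preceq$-increasing in $\pi$ and in $\varepsilon$.*

*(b) Let $q$ be a finite partition of $\mathcal K$ into cells of diameter at most $r_0\varepsilon$, and let $\pi^q$ be obtained from $\pi$ by collapsing each cell to its barycentre. Then $\Phi(\pi)\preceq\Phi_\varepsilon(\pi^q)$.*

*(c) If $\Phi(\pi_0)=\pi_0$, then $\Phi_\varepsilon^r(\pi_0)$ increases to a fixed point $\pi_\varepsilon$ of $\Phi_\varepsilon$. This limit increases with $\varepsilon$, and $B(\pi_\varepsilon)\ge B(\pi_0)-C\varepsilon$.*

*Proof.* If one experiment can be simulated from another, its posterior mean is smaller in convex order.

(a) If $\pi\preceq\pi'$, Strassen's theorem gives $M\sim\pi$ and $M'\sim\pi'$ with $\mathbb E[M'\mid M]=M$. Re-marking each point $m'$ by a draw of $M$ given $M'=m'$ turns the $\pi'$-experiment into the $\pi$-experiment. Thinning lowers $\varepsilon$.

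(b) Let $\bar m$ be the barycentre of the cell of $m$. Since $\bar m+(m-\bar m)/\varepsilon\in\operatorname{conv}\mathcal Y$, we can write
$$m=(1-\varepsilon)\bar m+\varepsilon\sum_y\theta_y(m)\,y$$
with $\theta(m)$ a probability vector. Keep each point of the $\pi^q$-experiment with probability $1-\varepsilon$, and re-mark it from $\pi$ conditioned on its cell. Re-mark each side point $y$ by $m\sim\pi$, and keep it with probability $\theta_y(m)$. The result has intensity $\langle X,m\rangle_t\,\pi(dm)$.

(c) Only the bound on $B$ does not follow from (a) and continuity. We first show that
$$Q(\alpha'-\alpha,\beta'-\beta)\ge0\qquad\text{whenever }\alpha\preceq\alpha',\ \beta\preceq\beta'.\tag{3}$$
The second derivative of $m\mapsto\int\ell(\langle m,m'\rangle_t)(\beta'-\beta)(dm')$ in a direction $v$ is
$$\int\frac{\langle v,m'\rangle_t^2}{\langle m,m'\rangle_t}\,(\beta'-\beta)(dm').$$
The integrand is convex in $m'$, so this is nonnegative, and (3) follows.

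Put $B_\varepsilon(\pi)=\psi(\pi+\varepsilon\omega)-\frac12Q(\pi,\pi)$. By (2), $|B_\varepsilon-B|\le C\varepsilon$. Suppose $\pi\preceq\pi'=\Phi_\varepsilon(\pi)$, and let $\pi^u=(1-u)\pi+u\pi'$. Then $\pi^u\preceq\pi'\preceq\Phi_\varepsilon(\pi^u)$, so (2) and (3) give
$$\frac d{du}B_\varepsilon(\pi^u)=Q\big(\Phi_\varepsilon(\pi^u)-\pi^u,\ \pi'-\pi\big)\ge0.$$
Thus $B_\varepsilon$ increases along the iteration. ∎

By (a), iterating $\Phi$ from the point mass at $\mathbb EX$ produces a fixed point. The set of fixed points is closed by continuity.

**Proof of Lemma 1.** Let $\xi$ collect the values $\langle X,v\rangle_t$ for $v\in V_t(\pi)$ and $t\in[T]$. For every finite $\Pi$ with marks in $\operatorname{supp}\pi$, continuity and the fixed point property give $\mathsf m_\pi(\Pi)\in V(\pi)$.

The likelihood of $\Pi$ is a fixed positive continuous function of $\xi$ times a product of linear forms in $\xi$. Such products span all polynomials. Hence $\mathbb E[Xg(\xi)]\in V(\pi)$ for all continuous $g$, and so $\bar X=\mathbb E[X\mid\xi]\in V(\pi)$.

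For $v\in V_t(\pi)$ we have $\langle X,v\rangle_t=\langle\bar X,v\rangle_t$. If $v$ is orthogonal to $V_t(\pi)$, this vanishes almost surely, which forces $v=0$. So the form is nondegenerate and $\bar X=PX$, proving (1).

Since $PX\in\mathcal K$, the kernel bounds persist. For measures supported on $V(\pi)$, the functions $Z$ and $\mathsf m$ are the same for $X$ and $PX$. The remaining claims follow. ∎

## Appendix B. Adding one node

Consider $k$ nodes, edge means $\lambda\langle X_i,X_j\rangle_t$, and a side observation $Y_i$ at rate $\varepsilon$ for each node. Let $D(k,\lambda,\varepsilon)$ be the divergence of $(A,Y)$ from the reference law, in which all edge counts are Poisson$(\lambda)$ and all side counts are Poisson$(\varepsilon)$. Put $D_n=D(n,1/n,0)$. The chain rule gives
$$0\le D(k,\lambda,\varepsilon)-D(k,\lambda,0)\le Ck\varepsilon.$$

Let $\mu$ be the posterior law of $(x_j)_{j\le k}$ and $M_j=\mu(x_j)$. Define
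$$\hat\pi=\frac1k\sum_j\delta_{M_j},\qquad \gamma=\frac1{k^2}\sum_{i,j}\|\operatorname{Cov}_\mu(x_i,x_j)\|_{\mathrm F}^2.$$
As in (2),
$$\partial_\lambda D=\sum_t\sum_{i<j}\mathbb E\,\ell\big(\mu\langle x_i,x_j\rangle_t\big).\tag{4}$$
Posterior means are martingales in $\lambda$, so $D$ is convex in $\lambda$. Finally, set
$$b(k,\lambda,\varepsilon)=D(k+1,\lambda,\varepsilon)-D(k,\lambda,\varepsilon)-k^{-2}\partial_\lambda D(k,\lambda,\varepsilon).$$
This is bounded when $k\lambda\le1$ and $\varepsilon\le1$.

**Lemma 5.** *For any prior on $\mathcal K^k$ observed through side observations at rate $\varepsilon$, we have $\int_0^\infty\mathbb E\gamma\,d\varepsilon\le C/k$.*

*Proof.* A point $(t,y)$ arrives at node $j$ at rate $\langle M_j,y\rangle_t$. It moves $M_i$ by $\operatorname{Cov}_\mu(x_i,\langle x_j,y\rangle_t)/\langle M_j,y\rangle_t$. The functionals $\langle\cdot,y\rangle_t$ span the dual of $E$. So the bounded quantity $\mathbb E\,k^{-1}\sum_i|M_i|^2$ has $\varepsilon$-derivative at least $ck\,\mathbb E\gamma$. ∎

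**Lemma 6.** *Suppose $k\to\infty$, $k\lambda\to1$, $\varepsilon\to0$, $\mathbb E\gamma\to0$, and $\hat\pi$ converges in law to a random measure $\pi$. Then $\pi$ is almost surely a fixed point, and $b\to\mathbb EB(\pi)$.*

*Proof.* The covariance matrix of $(x_j)$ has operator norm at most $k\sqrt\gamma$. By Cauchy–Schwarz, for any bounded $h$,
$$\frac1k\sum_j|\operatorname{Cov}_\mu(h,x_j)|^2\le\operatorname{Var}_\mu(h)\sqrt\gamma.\tag{5}$$
Also, $k^{-1}\sum_jx_j$ has $\mu$-variance at most $C\sqrt\gamma$.

Add node $k+1$, and let $N\subset[T]\times[k]$ be its multiset of edges. Its side observation is empty with probability $1-O(\varepsilon)$, and contributes $O(\varepsilon)$ to $D$. The conditional density of $N$ is
$$p(N)=\int\mu\Big[e^{-\lambda\sum_{t,j}(\langle x,x_j\rangle_t-1)}\prod_{(t,j)\in N}\langle x,x_j\rangle_t\Big]F(dx).$$
Under the reference law, the endpoints in $N$ are independent and uniform.

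Put $\Pi=\{(t,M_j):(t,j)\in N\}$, and let $M_j^+$ be the new posterior means. Replace the exponent by its mean, and apply (5) to one factor at a time. Do the same with an extra factor $x$ in the integral. Finally, apply (5) to the weight that turns $\mu$ into the new posterior of the old nodes. This gives, in probability,
$$p(N)-Z_{\hat\pi}(\Pi)\to0,\qquad M^+_{k+1}-\mathsf m_{\hat\pi}(\Pi)\to0,\qquad\frac1k\sum_{j\le k}|M_j^+-M_j|^2\to0.\tag{6}$$
The derivation of (6) uses only $\gamma\to0$. It does not require the old data to come from the model.

All densities and weights lie between $C^{-1-|N|}$ and $C^{1+|N|}$. So (6) also holds under $p$, and the node increment of $D$ tends to $\mathbb E\psi(\pi)$. By (4), $k^{-2}\partial_\lambda D\to\frac12\mathbb EQ(\pi,\pi)$.

Let $\hat\pi^+$ be the empirical law of $M_1^+,\dots,M_{k+1}^+$. For continuous $g,h$, exchangeability gives
$$\mathbb E[g(M^+_{k+1})h(\hat\pi^+)]=\mathbb E[\hat\pi^+(g)h(\hat\pi^+)].$$
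By (6), the limit of this identity is $\mathbb E[(\Phi(\pi)(g)-\pi(g))h(\pi)]=0$. Take $h(\pi)=\Phi(\pi)(g)-\pi(g)$, with $g$ in a countable dense set. ∎

**Lemma 7.** $\limsup_nD_n/n\le B^*(F)$.

*Proof.* By convexity in $\lambda$,
$$D\big(k+1,\tfrac1{k+1},\varepsilon\big)-D\big(k,\tfrac1k,\varepsilon\big)\le b\big(k,\tfrac1{k+1},\varepsilon\big)+C/k.$$
Average over $n^{3/4}\le k<n$ and $0\le\varepsilon\le n^{-1/2}$. The average of $b$ is at least $D_n/n-o(1)$. The average of $\mathbb E\gamma$ tends to zero by Lemma 5. Since $b$ is bounded, we can select $(k,\varepsilon)$ with $\mathbb E\gamma\to0$ and $b\ge D_n/n-o(1)$. Apply Lemma 6 along subsequences. ∎

## Appendix C. Labelling and counting

The *tree of $F$* has a root $o$ with position $X_o\sim F$. A vertex at position $x$ has children, marked by a time $t$ and a position $x'$, according to a Poisson process with intensity $\langle x,x'\rangle_tF(dx')$. Each vertex $v$ also carries a side observation $Y_v$ at rate $\varepsilon$.

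By the usual exploration coupling, neighbourhoods of fixed radius around any fixed number of nodes converge in total variation to independent copies of this tree. We use two further facts.

- Suppose each child carries a signal that depends only on its own position, and the posterior mean given such a signal has law $\pi$. By Poisson marking, the posterior mean of the parent, given the marked children and its side observation, has law $\Phi_\varepsilon(\pi)$.
- By Mecke's formula, for $g\ge0$, the expected sum over children $u$ of $g$ evaluated with $u$ deleted is at most $(T/w)\,\mathbb Eg$.

A *local labelling* $L$ maps such trees to a finite set and depends on boundedly many generations. Let $L_u$ be its value on the subtree of $u$. For a child $u$ of the root, let $L_{o\to u}$ be its value on the tree with the branch of $u$ deleted. List the children of the root in random order, and put
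$$\mathrm{In}=((t_u,L_u))_u,\qquad \mathrm{Out}=(L_{o\to u})_u.$$
Let $\pi^L$ be the law of $\mathbb E[X_o\mid L_o]$.

**Lemma 8.** *For every fixed point $\pi_0$ and every $\eta>0$, there are $\varepsilon$ and a local labelling $L$ with*
$$B(\pi^L)-H(\mathrm{Out}\mid\mathrm{In})\ge B(\pi_0)-\eta.$$

*Proof.* Let $\pi_\varepsilon$ be as in Lemma 4(c). The function $J(\varepsilon)=\int|m|^2\,d\pi_\varepsilon$ is increasing. Fix a small $\varepsilon>0$ at which $J'(\varepsilon)$ exists and is finite.

**Step 1: messages.** Give the vertices of generation $r$ conditionally independent messages $M_v$. Each is distributed as the posterior mean in the experiment $\pi_\varepsilon+\varepsilon\omega$, given $X=X_v$. Compute the messages of earlier generations by
$$M_v=\mathsf m_{\pi_\varepsilon+\varepsilon\omega}\big(\{(t_u,M_u):u\text{ a child of }v\}\cup Y_v\big).$$
Since $\pi_\varepsilon$ is a fixed point, these laws are consistent in $r$. They define messages on the whole tree.

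Let $\mathcal D_r$ be generated by the shape and time marks up to generation $r$, the $Y_v$ with $|v|<r$, and the $M_v$ with $|v|=r$. By Bayes' rule, a vertex $v$ of generation $r$ with parent $u$ enters the conditional law of the positions in earlier generations only through the factor $\langle x_u,M_v\rangle_{t_v}$. This law is unchanged by conditioning on $\mathcal D_R$ for $R>r$. In particular, $M_o=\mathbb E[X_o\mid\mathcal D_r]$.

**Step 2: $M_o$ is a function of the tree, its positions and its side observations.** Put
$$\Gamma_u=\sum_{t,y}\big|\operatorname{Cov}\big(X_o,\langle X_u,y\rangle_t\mid\mathcal D_{|u|+1}\big)\big|^2,\qquad\chi_r=\mathbb E\sum_{|u|=r}\Gamma_u.$$
Add side observations at rate $\delta$ in the generations before $R$. The new posterior mean $\widetilde M$ of the root has law $\Phi^R_{\varepsilon+\delta}(\pi_\varepsilon)\preceq\pi_{\varepsilon+\delta}$. Hence
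$$\mathbb E|\widetilde M-M_o|^2\le J(\varepsilon+\delta)-J(\varepsilon).$$
Keep only the event that exactly one point is added, divide by $\delta$, and apply Fatou's lemma. The computation in Lemma 5 gives $c\sum_{r<R}\chi_r\le J'(\varepsilon)$ for all $R$. Thus $\chi_r\to0$.

Let $\mathcal G_r$ be generated by the marked tree and positions up to generation $r$, and the $Y_v$ with $|v|<r$. Given $\mathcal G_r$, the messages of generation $r$ are independent. Use a superscript $-v$ for quantities computed after deleting such a vertex $v$, whose parent is $u$.

Restoring $v$ multiplies the posterior by $\langle x_u,M_v\rangle_{t_v}$. Since $M_v\in\operatorname{conv}\mathcal Y$, this gives $|M_o-M_o^{-v}|^2\le C\,\Gamma_u^{-v}$. The Efron–Stein inequality and Mecke's formula yield
$$\mathbb E\big|M_o-\mathbb E[M_o\mid\mathcal G_r]\big|^2\le\mathbb E\sum_{|v|=r}|M_o-M_o^{-v}|^2\le C\chi_{r-1}\to0.$$

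**Step 3: rounded messages determine the exact ones.** Take a partition $q$ as in Lemma 4(b), and let $U_v$ be the cell of $M_v$. Then
$$\Phi_\varepsilon(\pi_\varepsilon^q)\succeq\Phi(\pi_\varepsilon)\succeq\pi_0.$$
Define $\widehat M_r$ as $\mathbb E[X_o\mid\mathcal D_r]$ with the boundary messages replaced by their cells. It is a conditional expectation of $M_o$, and its law is $\Phi_\varepsilon^r(\pi_\varepsilon^q)\succeq\Phi_\varepsilon^{r-1}(\pi_0)$. So its second moment tends to $J(\varepsilon)$, and $\widehat M_r\to M_o$ in $L^2$.

Consequently $M_o$ and $U_o$ are measurable functions of the marked shape, the $Y_v$, and the $U_v$ with $v\ne o$. Given $\zeta>0$, choose $r$ so large that the first $r$ generations of these data predict $U_o$ with error probability at most $\zeta$, and $M_o$ within $\zeta$ in $L^2$.

**Step 4: the labels.** Set $L^0_v=U_v$ and
$$L_v^{j+1}=\big(U_v,\ Y_v,\ \{(t_u,L^j_u):u\text{ a child of }v\}\big).$$
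Replace the last two entries by a symbol $*$ when together they contain more than $k_0$ points. The alphabet is finite, and $L^j_v$ is a function of $L^{j+1}_v$. So $L_o=L^r_o$ is determined by $U_o$, $Y_o$ and the children's marks $(t_u,L_u)$.

Take $k_0$ so large that a $*$ occurs in $L_o$ with probability at most $\zeta$. Then $U_o$ can be predicted from $Y_o$ and the children's marks with error probability at most $2\zeta$. Also, $\mathbb E[X_o\mid L_o]=\mathbb E[M_o\mid L_o]$ tends to $M_o$ in $L^2$ as $\zeta\to0$.

By Step 2, $U_v$ can be approximated in probability by a function of boundedly many generations of the subtree of $v$. Use a sufficiently good approximation in place of $U_v$. Now $L$ is local, the prediction error is at most $3\zeta$, and $\pi^L\to\pi_\varepsilon$ as $\zeta\to0$.

Given $\mathrm{In}$, the list $\mathrm{Out}$ is determined by $Y_o$ and by the corrections to the predicted cells, one prediction for each child. By Mecke's formula, the expected number of wrong predictions is at most $C\zeta$. The expected number of children is at most $C$. Hence
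$$H(\mathrm{Out}\mid\mathrm{In})\le C\varepsilon\log(1/\varepsilon)+C\zeta\log(|q|/\zeta).$$
Choose $\varepsilon$ small, then $\zeta$ small, and use Lemma 4(c). ∎

Now let $P$ be a projection satisfying (1), possibly the identity, and let $\bar F$ be the law of $PX$. In the tree of $F$, the projected children of a vertex at $x$ have intensity $\langle Px,x'\rangle_t\bar F(dx')$. So the projected tree is the tree of $\bar F$.

Let $L$ be a local labelling for $\bar F$, and draw $A\sim P_n^F$. Using the positions $PX_i$ and fresh side observations of them, label each directed edge $i\to j$ by applying $L$ at $i$ with that edge deleted. Use a default label if the relevant neighbourhood is not a tree.

The *star* $S_i$ lists the half-edges of node $i$ in random order. Each has a type $(t,a,a')$, consisting of its time, incoming label and outgoing label. The limiting empirical law of the stars depends only on $\bar F$ and $L$.

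Given $\mathbf S=(S_i)$, the graph is a matching that pairs type $(t,a,a')$ with type $(t,a',a)$. Let $R_n$ be the expected divergence of the conditional law of this matching from the uniform law on all such matchings. Let $\bar f(\mathbf S)$ be the mean of $f$ under the uniform law, with loops discarded.

**Lemma 9.** *With $B$ computed for $\bar F$,*
$$0\le\frac{R_n}n\le\frac{D_n(F)}n-B(\pi^L)+H(\mathrm{Out}\mid\mathrm{In})+o(1).$$
*Moreover, $|\mathbb Ef(A)-\mathbb E\bar f(\mathbf S)|\le C\sqrt{nR_n}$ for every Lipschitz $f$.*

*Proof.* Let $e$ be the number of edges, and let $A^*$ be the graph with the half-edges ordered at each node. Each multigraph has $\prod_i\deg_i!/\prod A_{ij}(t)!$ ordered versions. Writing out the reference probabilities gives
$$D_n=-H(A^*)+n\,\mathbb E\log\deg_1!+\mathbb E[e]\log n+T(n-1)/2.\tag{7}$$
If $N_{taa'}$ half-edges have type $(t,a,a')$, there are at most $\prod\sqrt{N_{taa'}!}$ admissible matchings. Therefore
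$$H(A^*)\le nH(S_1)+\tfrac12\sum_{t,a,a'}\mathbb E\log N_{taa'}!-R_n.\tag{8}$$

Put $p_a=\mathbb P(L_o=a)$, $m_a=\mathbb E[X_o\mid L_o=a]$ and $z_{taa'}=\langle m_a,m_{a'}\rangle_t$, all in the tree of $\bar F$. Local convergence and Mecke's formula give
$$N_{taa'}/n\to n_{taa'}:=p_ap_{a'}z_{taa'}.$$
Degrees have uniformly exponential tails, so we may pass to the limit in expectations and entropies. Stirling's formula gives
$$\tfrac12\sum\mathbb E\log N_{taa'}!=\mathbb E[e]\log n+n\sum n_{taa'}\big(\log p_a+\tfrac12\log z_{taa'}-\tfrac12\big)+o(n).$$
A list $\mathrm{In}=((t_l,a_l))_l$ has probability $e^{-T}\prod_lp_{a_l}\,Z_{\pi^L}(\{(t_l,m_{a_l})\})/\deg!$. Thus
$$H(S_1)-\mathbb E\log\deg_1!\to T-\psi(\pi^L)-\sum n_{taa'}\log p_a+H(\mathrm{Out}\mid\mathrm{In}).$$
Substitute into (7) and (8). The terms in $\log n$ and $\log p_a$ cancel, and the first claim follows.

Expose a uniform matching one pair at a time. A switching changes $f$ by at most four, so Azuma's bound makes $f$ sub-Gaussian with variance proxy $Ce$. The entropy inequality
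$$\mathbb E_{\mathbb P}\,g\le\mathrm{KL}(\mathbb P\|\mathbb Q)+\log\mathbb E_{\mathbb Q}\,e^{g}\tag{9}$$
then bounds $|\mathbb E[f\mid\mathbf S]-\bar f(\mathbf S)|$ by $C\sqrt e$ times the square root of the conditional divergence. Take expectations and use Cauchy–Schwarz. ∎

## Appendix D. Proof of Theorem 1

**Step 1: the limiting divergence.** Apply Lemmas 8 and 9 with $P$ the identity, and combine with Lemma 7. This gives $D_n/n\to B^*(F)$.

Rescaling $X$ by $\sqrt s$ shows that $g(s)=\lim_kD(k,s/k,0)/k$ exists for all $s>0$, since changing the reference rate adds only explicit terms. By (4), $g$ is convex and the convergence is locally uniform. Also $g(1)=B^*(F)$.

**Step 2: part 1.** Apply Lemma 8 to an optimal fixed point of $F^\circ$. Use the resulting labelling on graphs from both $F$ and $F^\circ$. Since $B^*(F)=B^*(F^\circ)$, Lemma 9 gives $R_n\le\eta n+o(n)$ for both.

Let $f$ be Lipschitz. Both laws are exchangeable, so we may symmetrize $f$ over node permutations. The two star sequences $\mathbf S,\mathbf S'$ have the same limiting empirical law. After permuting nodes, they therefore agree outside nodes carrying $h$ half-edges in total, where $\mathbb Eh=o(n)$.

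We claim that $|\bar f(\mathbf S)-\bar f(\mathbf S')|\le Ch$. For each type, inject the smaller set of half-edges into the larger, fixing the common ones. Take a uniform matching of the larger sets, delete the surplus half-edges, and pair their orphaned partners uniformly. By symmetry this gives a uniform matching of the smaller sets. The two graphs differ in at most $Ch$ edges, which proves the claim.

By Lemma 9, the expectations of $f$ under the two models differ by at most $C\sqrt\eta\,n+o(n)$, uniformly in $f$. Kantorovich duality and $\eta\to0$ give $d_n(F,F^\circ)\to0$.

**Step 3: two posteriors on one graph.** Suppose that $F,F'$ are reduced and $\liminf_nd_n(F,F')=0$. We will show that they are isometric. By Lemma 3, along a subsequence,
$$\kappa_n:=n^{-1}\mathrm{KL}(P_n^F\|P_n^{F'})+n^{-1}\to0.$$
Put $\varepsilon_n=\sqrt{\kappa_n}$.

Generate $(X,A)$ from $F$. Given $A$, draw positions $X'$ from the posterior under $F'$, independently of $X$. Attach side observations $Y$ to $X$ and $Y'$ to $X'$, at a rate $\varepsilon\le\varepsilon_n$. The construction is exchangeable. The law of $(A,X',Y')$ is within divergence $n\kappa_n$ of its law under the model $F'$.

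Restrict to the first $k$ nodes, with $\lambda=1/n$. Compute $M_j,\gamma,p$ from $(A,Y)$ by Bayes' rule for $F$. Compute $M_j',\gamma',p'$ from $(A,Y')$ by Bayes' rule for $F'$. Let $\tilde p$ be the true conditional density of the next node's edges $N$, given $(A,Y,Y')$ on the first $k$ nodes.

Choose $\delta_n\to0$ so slowly that
$$\varepsilon_n\log(1/\varepsilon_n)+\sup_{k\ge n/2,\ 1/2\le s\le1}|D(k,s/k,0)/k-g(s)|=o(\delta_n).$$
We average over $(1-2\delta_n)n\le k<(1-\delta_n)n$ and $0\le\varepsilon\le\varepsilon_n$, and establish three claims.

*(i) The averages of $\mathbb E\gamma$ and $\mathbb E\gamma'$ tend to zero.* For $\gamma$ this is Lemma 5. For $\gamma'$, split $[0,\varepsilon_n]$ into $R=\lceil n\kappa_n^{3/4}\rceil$ equal blocks. Let $\xi_l\in[0,1]$ be the average of $\gamma'$ over block $l$, divided by a constant upper bound for $\gamma'$.

Under the model $F'$, Lemma 5 bounds the conditional mean of $\xi_l$, given the data at the start of the block, by $\beta=CR/(k\varepsilon_n)$. So under that model $\mathbb E\exp(\sum_l\xi_l)\le e^{2\beta R}$. By (9), the true mean of $R^{-1}\sum_l\xi_l$ is at most
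$$n\kappa_n/R+2\beta\le C\kappa_n^{1/4}.$$

*(ii) The average total variation distance between $\tilde p$ and each of $p,p'$ tends to zero.* Reveal the nodes in order. The chain rule gives
$$\sum_k\mathbb E\,\mathrm{KL}(\tilde p\|p)\le H(Y'),\qquad\sum_k\mathbb E\,\mathrm{KL}(\tilde p\|p')\le H(Y)+n\kappa_n.$$
In the first sum, each term is a conditional mutual information between $N$ and part of $Y'$. The second sum consists of the analogous terms for $Y$ and of terms from the chain rule for the divergence of $(A,Y')$. Both right-hand sides are $o(\delta_nn)$, and Pinsker's inequality proves the claim.

*(iii) The average of $b(k,1/n,\varepsilon)$ is at least $B^*(F)-o(1)$.* The node increments telescope, with average
$$\frac{(1-\delta_n)g(1-\delta_n)-(1-2\delta_n)g(1-2\delta_n)}{\delta_n}+o(1)=g(1)+g'_-(1)+o(1),$$
where $g'_-$ is the left derivative. With $s=k/n$, convexity in $\lambda$ gives
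$$k^{-2}\partial_\lambda D(k,1/n,\varepsilon)\le\frac{g(1)-g(s)+o(\delta_n)}{1-s}\le g_-'(1)+o(1).$$
Subtracting proves the claim.

Since $b$ is bounded, we can select $(k,\varepsilon)$ for which the conclusions of (i)–(iii) all hold. Pass to a subsequence along which the empirical law of the pairs $(M_j,M_j')$ converges in law to a random measure $\pi$ on $\mathcal K\times\mathcal K'$. Call its marginals $\pi_1,\pi_2$.

By Lemma 6 and (iii), $\pi_1$ is a fixed point with $\mathbb EB(\pi_1)\ge B^*(F)$. So it is almost surely optimal.

By (i), the approximations (6) hold for both posteriors. Let $\Pi$ now be a Poisson process whose marks are pairs $(m,m')$. Unprimed functions read the first coordinate and primed functions the second. By (ii) and (6), almost surely $\pi$ satisfies
$$Z_{\pi_1}(\Pi)=Z'_{\pi_2}(\Pi)\tag{10}$$
for almost every $\Pi$. By continuity, this extends to every finite $\Pi$ with marks in $\operatorname{supp}\pi$.

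Finally, (ii) allows us to replace $\tilde p$ by $p$ in the exchangeability argument of Lemma 6, applied to the pairs. It shows that, almost surely,
$$\big(\mathsf m_{\pi_1}(\Pi),\ \mathsf m'_{\pi_2}(\Pi)\big)\sim\pi\tag{11}$$
when $\Pi$ has density $Z_{\pi_1}$ with respect to the reference process of $\pi$. Fix one $\pi$ with all these properties.

**Step 4: the isometry.** Adding a point $(t,m)$ multiplies $Z_{\pi_1}(\Pi)$ by $\langle\mathsf m_{\pi_1}(\Pi),m\rangle_t$. So (10) gives
$$\langle\mathsf m_{\pi_1}(\Pi),m\rangle_t=\langle\mathsf m'_{\pi_2}(\Pi),m'\rangle_t\qquad\text{for }(m,m')\in\operatorname{supp}\pi.$$
By (11) and continuity,
$$\langle u,m\rangle_t=\langle u',m'\rangle_t\qquad\text{for all }(u,u'),(m,m')\in\operatorname{supp}\pi.\tag{12}$$

Since $F$ is reduced and $\pi_1$ is optimal, some support points have first coordinates whose $t$-components form a basis of $E_t$. Map this basis to the $t$-components of the corresponding second coordinates. By (12) and nondegeneracy, the resulting map $O_t:E_t\to E_t'$ is injective and preserves the forms. Thus $\dim E_t\le\dim E_t'$.

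Exchanging the roles of $F$ and $F'$ gives the reverse inequality, so $O_t$ is bijective. Then (12) implies $m'(t)=O_tm(t)$ on all of $\operatorname{supp}\pi$.

Identify $E'$ with $E$ through these maps, so that $\pi_1=\pi_2$. The products in (10) span all polynomials on $E$. Therefore $F$ and $F'$, multiplied by the same positive exponential factor, have the same moments. Both are compactly supported, so $F=F'$.

**Step 5: conclusion.** Isometric models have the same network law. So part 1 gives the equivalence in part 2, and Lemma 3 gives the divergence bounds. For a rejection region $\mathcal R$,
$$P_n^{F'}(\mathcal R)\log\frac1{P_n^F(\mathcal R)}\le\mathrm{KL}(P_n^{F'}\|P_n^F)+\log2,$$
which gives the statement about tests.

If $\liminf_nd_n(F,F')=0$, then part 1 gives the same for $F^\circ$ and $F'^\circ$. These are reduced, and hence isometric by Steps 3 and 4.

In the situation of part 3, we therefore have $d_n\ge\delta$ for some $\delta\in(0,1]$ and all large $n$. Threshold $f_{F,F'}$ midway between its two means. By Lemma 3 this test has exponentially small errors, even after $\delta n/4$ edges are altered. ∎

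## Appendix E. Proofs of Lemma 2 and Theorem 2

**Proof of Lemma 2.** Suppose a model splits into independent blocks of snapshots. Then $Z$ factorizes, $\Phi$ acts separately on the block marginals, and $B$ is additive. So the visible part can be computed block by block. This settles the case $\rho=0$ and reduces the case $\rho>0$ to one segment.

Within a segment,
$$\mathbb E[X(t)\mid X(s)]=\rho^{|t-s|}X(s)+(1-\rho^{|t-s|})\,\mathbb EX(t).$$
Let $P_s$ be the projection onto $V_s$. By (1), both $\mathbb EX(t)$ and $\mathbb E[X(t)\mid P_sX(s)]$ lie in $V_t$, and $\mathbb E[X(s)\mid P_sX(s)]=P_sX(s)$. Hence $P_sX(s)\in V_t$ almost surely, so $V_s\subset V_t$.

By symmetry, all the $V_t$ in the segment coincide. The projected trajectory is then the same resampling chain, driven by a projection of $F_k$. ∎

**Proof of Theorem 2.** Each $\Theta_{\mathcal C}$ is compact in the Wasserstein distance $W_1$ on $(\mathbb R^d)^T$. Coupling the positions gives $d_n\le CW_1$. So the required nets exist.

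Let $F$ be the true law. By Lemma 3, with probability at least $1-4n^2e^{-cn\delta_n^2}$, every $f_{G,G'}$ is within $n\delta_n/2$ of its mean. This probability exceeds $1-e^{-\sqrt n}$ for large $n$. On this event, $\operatorname{fit}(F)\le\delta_n$ even after the permitted alterations.

If also $\operatorname{fit}(F')\le\delta_n$, then the means of every $f_{G,G'}$ under $F$ and $F'$ differ by at most $2n\delta_n$. Taking $G,G'$ to be the net points nearest to $F,F'$ gives $d_n(F,F')\le6\delta_n$.

For part 1, it remains to show that
$$\liminf_n\ \inf_{F'\in\Theta_{\mathcal C'}}d_n(F,F')>0$$
whenever $\mathcal C'$ omits some $\eta_k\in\mathcal C$. If not, compactness gives one $F'\in\Theta_{\mathcal C'}$ with $\liminf_nd_n(F,F')=0$. By Theorem 1, the visible parts of $F$ and $F'$ are then isometric.

By Lemma 2, the visible part of $F'$ has the same marginal $\bar G$ at times $\eta_k-1$ and $\eta_k$. So $\bar F_{k-1}$ and $\bar F_k$ are both isometric to $\bar G$. For $\rho=0$, this contradicts visibility.

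For $\rho>0$, the positions at these two times are independent under $F^\circ$, while under $F'^\circ$ they have cross-covariance $\rho\operatorname{Cov}(\bar G)$. So $\bar G$ is a point mass, which again contradicts visibility.

For part 2 with $\rho=0$, replace $F_k$ by $F_{k-1}$. With $\rho>0$, replace both by the point mass $\bar F_k$. The new model lies in $\Theta_{\mathcal C\setminus\{\eta_k\}}$ and has an isometric visible part. Theorem 1 gives the equivalence. ∎
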